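\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\G{\mathcal{G}}
\def\D{\mathcal{D}}
\def\M{\mathcal{M}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Stab}{Stab}

\title[Exotic homology 4-spheres]{Real Bauer--Furuta invariants: gluing and exotic homology 4-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct an integral homology 4-sphere with infinitely many smooth structures. We also find infinitely many smooth structures on $S^1\times L(4,1)$, on $L(4,1)\times[0,1]$, and on a closed nonorientable 4-manifold. They are obtained by a surgery along loops of order four. We distinguish them by gluing the real Bauer--Furuta invariants of finite covers along $S^1\times S^2$ and $T^3$.
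\end{abstract}

\maketitle

\section{Introduction}

The Bauer--Furuta invariant \cite{BF} is the stable homotopy class of the Seiberg--Witten map of a closed 4-manifold. Bauer \cite{Bauer} and Manolescu \cite{Man} proved gluing theorems for it along $S^3$ and along rational homology spheres. Khandhawit, Lin and Sasahira \cite{KLS} allowed 3-manifolds with $b_1>0$. They applied their theorem to surgery along loops, and proposed cut-and-paste along the 3-torus as a way to obtain results that the Seiberg--Witten invariant cannot give.

Manifolds with $b_2=0$ are a basic test for such a program. The $S^1$-equivariant Bauer--Furuta invariant of a rational homology 4-sphere is the identity \cite[Proposition 2.3]{Bauer}. As far as we know, no closed orientable 4-manifold with $b_2=0$ has been shown to have two smooth structures. Levine--Lidman--Piccirillo \cite{LLP} and Stipsicz--Szab\'o \cite{SS} constructed exotic definite manifolds with $\pi_1=\Z/2$, the latter with $b_2$ as small as one. Lidman and Piccirillo \cite{LP} distinguished two rational homology 4-spheres with the same cohomology ring, without showing that they are homeomorphic. Our main result is the following.

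\begin{thm}\label{thm sphere}
There is a closed oriented topological 4-manifold $X$ with $H_*(X;\Z)\cong H_*(S^4;\Z)$ which has infinitely many pairwise nondiffeomorphic smooth structures.
\end{thm}

The method also applies to some familiar manifolds.

\begin{thm}\label{thm hopf}
Each of the following has infinitely many pairwise nondiffeomorphic smooth structures:
\begin{enumerate}[(i)]
\item any closed smooth 4-manifold which is finitely covered by $S^1\times L(4,1)$;
\item $S^1\times Y$, where $Y$ is a closed oriented 3-manifold with a spherical summand $S^3/\Gamma$ such that $4$ divides $|\Gamma|$.
\end{enumerate}
\end{thm}

We use the real Seiberg--Witten equations of Tian--Wang \cite{TW}. For free involutions these are Nakamura's $\mathrm{Pin}^-(2)$-monopole equations \cite{N1,N2}.

\begin{defi}
A \emph{real structure} on an oriented 4-manifold $X$ consists of a double cover $\tilde X\to X$, nontrivial over every component, a spin$^c$ structure on $\tilde X$, and an antilinear isometric involution $I$ of its spinor bundles. We require $I$ to cover the deck transformation $\iota$ and to commute with Clifford multiplication. The same definition applies to 3-manifolds.

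Let $\lambda\in H^1(X;\Z/2)$ classify the cover, and let $\Z_\lambda$, $\R_\lambda$ be the associated local systems. A loop is \emph{odd} if $\lambda$ is nonzero on it. We call $X$ \emph{$\lambda$-acyclic} if $H^*(X;\R_\lambda)=0$.
\end{defi}

For an \emph{admissible} real structure (Definition \ref{def adm}), the Seiberg--Witten map has a degree $\deg(X)\in\Z_{\ge0}$. This is the numerical form of the real Bauer--Furuta invariant, studied by Miyazawa \cite{Miy} and Baraglia \cite{Bar}. The difficulties in \cite{KLS} come from the Picard torus of the 3-manifold. If $\lambda$ is nonzero on $S^1\times S^2$ or $T^3$, the real Picard torus is a point, and the gluing formula is a product. The precise setup is given in Section \ref{sec gluing}.

\begin{thm}\label{thm gluing}
Let $X$ be a closed, possibly disconnected 4-manifold with an admissible real structure. Let $X^\#$ be obtained from $X$ by sums along pairs of circles or tori on which $\lambda$ is nonzero. Then $X^\#$ is admissible, and
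\[
\deg(X^\#)=2^k\deg(X)\quad\text{for some }k\in\Z.
\]
\end{thm}

Let $M$ be the mapping torus of complex conjugation on the Brieskorn sphere $\Sigma(2,3,7)$. We will show that $\deg(M)$ is odd and at least $3$, and that $M$ contains a loop $\mu$ with $\pi_1(M)/\langle\!\langle\mu^4\rangle\!\rangle\cong\Z/4$. Given an orientation-preserving embedded loop $x$ in a 4-manifold $Z$, let $Z_n$ be obtained by replacing tubular neighborhoods of $n$ parallel copies of $x$ by copies of the exterior of $\mu$.

\begin{thm}\label{thm surgery}
Let $Z$ be closed and connected. Suppose that
\begin{enumerate}[(i)]
\item $x$ lies in the interior of a compact connected 4-dimensional submanifold $V\subset Z$ such that $\pi_1(V)$ is finite or virtually cyclic, and $x$ has order $4$ in $\pi_1(V)$;
\item there are a connected finite spin cover $Z'\to Z$ and a homomorphism $\varphi\colon\pi_1(Z')\to\Z/4$ such that, for $\lambda=\varphi \bmod 2$, the manifold $Z'$ is $\lambda$-acyclic and some odd loop $x'\subset Z'$ maps homeomorphically to $x$.
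\end{enumerate}
Then every $Z_n$ is homeomorphic to $Z$. The corresponding cover $Z_n'$ has an admissible real structure whose degree is odd and at least $3^n$, and whose double cover is given by $\lambda$ away from the surgeries. Each diffeomorphism type occurs only finitely often among the $Z_n$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm hopf}]
For (i), take $V=Z$ and $Z'=S^1\times L(4,1)$. Let $\varphi$ be the projection to $\pi_1(L(4,1))$, and let $x'$ represent a generator of this group.

For (ii), the Sylow 2-subgroups of $\Gamma$ are cyclic or generalized quaternion, so $\Gamma$ has an element $x$ of order $4$. Let $V$ be the product of an interval with the punctured $S^3/\Gamma$. Let $Y'\to Y$ correspond to the preimage of $\langle x\rangle$ under $\pi_1(Y)\to\Gamma$, and put $Z'=S^1\times Y'$. Extend $\pi_1(Y')\to\langle x\rangle=\Z/4$ by sending the circle factor to $1$. This factor is odd, so $Z'$ is $\lambda$-acyclic by the K\"unneth formula.
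\end{proof}

Exotic nonorientable 4-manifolds have been known since Cappell--Shaneson \cite{CS1}. Whether a closed one can have infinitely many smooth structures is recorded as open by Torres \cite{Tor} and Baykur \cite[Question 7]{Bay}.

\begin{cor}
There is a closed nonorientable 4-manifold with infinitely many smooth structures.
\end{cor}

\begin{proof}
Let $\sigma$ be the deck transformation of $L(4,1)\to L(8,1)$. Apply Theorem \ref{thm hopf}(i) to the quotient of $S^1\times L(4,1)$ by $(z,y)\mapsto(\bar z,\sigma y)$.
\end{proof}

The next corollary concerns the smooth $s$-cobordism problem for spherical 3-manifolds; see \cite{CS2,Chen} for earlier work.

\begin{cor}
Let $Y=S^3/\Gamma$ with $|\Gamma|$ divisible by $4$. Infinitely many pairwise nondiffeomorphic smooth 4-manifolds are homeomorphic to $Y\times[0,1]$. In particular, there are smooth $s$-cobordisms from $Y$ to itself that are topologically, but not smoothly, products.
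\end{cor}

\begin{proof}
Perform the surgeries on $Z=S^1\times Y$ inside $V=[0,1]\times Y$. Each $V_n$ is homeomorphic to $V$ by Proposition \ref{pro homeo}, and $Z_n$ is obtained by identifying its two ends. The mapping class group of $Y$ is finite \cite{McC}. Hence one diffeomorphism type of $V_n$ accounts for only finitely many types of $Z_n$.
\end{proof}

\begin{rmk}
The closest earlier work is Miyazawa's construction of exotic $\R P^2$-knots \cite{Miy}. He obtained 2-knots of degree $3$ from the same involution of $\Sigma(2,3,7)$, using a gluing theorem for real invariants, and collapsed a knot group by giving its meridian order two. We follow this idea, and the analysis behind Theorem \ref{thm gluing} is standard. The new points are the surgery at order four, which is available in $\lambda$-acyclic manifolds, its detection in finite covers, and a homology sphere having a cover of nonzero degree. Varying the distinguished loop in a mapping torus goes back to Plotnick \cite{Pl}.
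\end{rmk}

\begin{rmk}
The surgery needs torsion in the fundamental group, and the homology sphere of Theorem \ref{thm sphere} has infinite fundamental group. We obtain no result on $S^4$ or $S^1\times S^3$.
\end{rmk}

\section{Outline of the constructions and proofs}

\subsection{The degree and its gluing formula}
Section \ref{sec degree} defines the degree and gives two sources of nonvanishing. The degree of a $\lambda$-acyclic manifold is odd, because there is exactly one reducible solution. The degree of a suitable quotient of a product of Riemann surfaces is $2$. Section \ref{sec gluing} proves Theorem \ref{thm gluing}. Each neck carries a single nondegenerate solution, so no Floer theory is needed.

\subsection{The surgery}
Section \ref{sec surgery} studies the pair $(M,\mu)$. The relation $\mu^4=1$ kills $\pi_1(\Sigma(2,3,7))$. Hence the surgery preserves the fundamental group and, by Freedman's work, the homeomorphism type. Along an odd loop, it multiplies the degree by $\deg(M)$.

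\subsection{The homology sphere}
A homology sphere has no connected double cover, so we must pass to a finite cover before the degree is defined. In Section \ref{sec sphere} we start from a quotient of $\Sigma_2\times\Sigma_2$ with Euler characteristic $2$, and kill its first homology by nine fiber sums. A finite cover of the result is a sum of manifolds of the two kinds above. A circle sum with $S^1\times\Sigma(2,3,5)$ then supplies a loop of order four.

\section{The real degree}\label{sec degree}

\subsection{Setup}
Let $X$ be closed and connected, with a metric and a real structure. We recall the basic facts from \cite{N1,N2}. Real structures with a given $\lambda$, when they exist, form a torsor over $H^2(X;\Z_\lambda)$. The class $c_1$ of the spin$^c$ structure on $\tilde X$ is anti-invariant. We write $b^1_\lambda$ and $b^+_\lambda$ for the Betti numbers with coefficients in $\R_\lambda$.

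\begin{ex}\label{ex flat}
Let $X$ be spin and let $\varphi\colon\pi_1(X)\to\Z/4$ be onto. Identify $\Z/4$ with the group generated by the quaternion $j$, acting on spinors from the right. On the double cover given by $\varphi\bmod2$, twist the spin structure by the remaining holonomy $\pm1$. For an odd element $\gamma$, the formula $(I\psi)(p)=\psi(\gamma p)\varphi(\gamma)$ on the universal cover defines a real structure.
\end{ex}

A \emph{configuration} is an $I$-invariant pair $(A,\psi)$ of a spin$^c$ connection and a positive spinor on $\tilde X$. Two such connections differ by an element of $i\Omega^1(X;\R_\lambda)$. The gauge group is
\[
\G=\{u\colon\tilde X\to S^1\mid u\circ\iota=\bar u\},\qquad
\pi_0\G=H^1(X;\Z_\lambda)\cong\Z^{b^1_\lambda}\oplus\Z/2,
\]
where the constant $-1$ generates $\Z/2$. The stabilizer of $(A,\psi)$ is $\{\pm1\}$ if $\psi=0$, and is trivial otherwise. We consider the equations
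\begin{equation}\label{eq sw}
(D_A+\Theta)\psi=0,\qquad \tfrac12F^+_{A^t}=q(\psi)+\eta .
\end{equation}
Here $q$ is the usual quadratic map, $\eta\in i\Omega^+(X;\R_\lambda)$, and $\Theta\colon S^+\to S^-$ is a complex linear bundle map commuting with $I$. We take $\Theta=0$ except in Proposition \ref{pro degM}.

Over a ball in $X$ these are the ordinary Seiberg--Witten equations, so their local theory is unchanged. The Weitzenb\"ock formula gives
\begin{equation}\label{eq weitz}
\Delta|\psi|^2+|\nabla_A\psi|^2+c|\psi|^4\le C|\psi|^2,\qquad c>0.
\end{equation}
One can take $C=0$ on a region where $\eta=\Theta=0$ and the scalar curvature is nonnegative. As usual, it follows that the space of solutions modulo $\G$ is compact.

Let $\D$ be the linearization of \eqref{eq sw} together with gauge fixing. At $(A,0)$ it is $(d^*+d^+)\oplus(D_A+\Theta)$, acting on twisted forms and $I$-invariant spinors. Its real index is
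\begin{equation}\label{eq index}
\ind\D=\tfrac18\big(c_1^2-\sigma(\tilde X)\big)+b^1_\lambda-b^+_\lambda .
\end{equation}
A solution is \emph{nondegenerate} if $\D$ is invertible there. The configuration space is affine, so the line bundle $\det\D$ has two orientations. Either one assigns a sign $\epsilon(z)$ to each nondegenerate solution $z$.

\subsection{Definition and invariance}

\begin{defi}\label{def adm}
A real structure is \emph{admissible} if on every component
\begin{enumerate}
\item[(A1)] $\ind\D=0$;
\item[(A2)] $\G$ preserves the orientations of $\det\D$;
\item[(A3)] $b^+_\lambda>0$ or $b^1_\lambda=0$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem generic}
For an admissible real structure there is a form $\eta$, supported in any given ball, for which all solutions are nondegenerate.
\end{lem}

\begin{proof}
Irreducible solutions are nondegenerate for generic $\eta$, by the usual Sard--Smale and unique continuation argument. If $b^+_\lambda>0$, there is no reducible solution for generic $\eta$.

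Otherwise $b^+_\lambda=b^1_\lambda=0$. There is then exactly one reducible solution $(A,0)$ up to gauge, and $D_A$ has index zero. Replacing $\eta$ by $\eta+d^+a$ replaces $A$ by $A+a$. Let $\phi$ and $\chi$ be nonzero elements of the kernel and cokernel of $D_A$. By unique continuation they are both nonzero at some point of the ball, so $\int\langle a\cdot\phi,\chi\rangle\ne0$ for some $a$ supported there. A small multiple of $a$ lowers the dimension of the kernel. Thus we can make $D_A$ invertible, and this condition is open in $\eta$.
\end{proof}

For such an $\eta$ and connected $X$, define
\begin{equation}\label{eq deg}
\deg(X)=\Big|\sum_{[z]}\frac{2\,\epsilon(z)}{|\Stab(z)|}\Big|,
\end{equation}
where the sum is over gauge orbits of solutions. For disconnected $X$ we take the product over components.

To see that this is an invariant, let $\mathcal S$ be the Coulomb slice $d^*(A-A_0)=0$. The harmonic gauge transformations act on it and form a group isomorphic to $\pi_0\G$. Choose a complement $\Gamma_0$ to $\{\pm1\}$ in this group. It acts freely and properly on $\mathcal S$. The equations define an oriented Fredholm section of index zero over the Hilbert manifold $\mathcal S/\Gamma_0$, with compact zero set. The sum in \eqref{eq deg} is its signed number of zeros. The usual cobordism argument shows that it is independent of the metric, $\eta$ and $\Theta$. There is no wall crossing, since $\mathcal S/\Gamma_0$ is smooth at reducibles and the cobordism need not be invariant under $-1$.

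Let $Z$ be any closed connected smooth 4-manifold. Let $\delta_k(Z)$ be the supremum of the degrees of all admissible real structures on connected oriented covers of $Z$ with at most $k$ sheets. We set $\delta_k(Z)=0$ if there are none.

\begin{lem}\label{lem finite}
The diffeomorphism invariant $\delta_k(Z)$ is finite.
\end{lem}

\begin{proof}
There are finitely many covers $X$, orientations and classes $\lambda$. Fix these and a metric. If the degree is nonzero, the unperturbed equations have a solution. This bounds the self-dual part of $c_1$, by \eqref{eq weitz}. Condition (A1) determines $c_1^2$, so $c_1$ lies in a bounded subset of $H^2(X;\R_\lambda)$. Changing the real structure by $e\in H^2(X;\Z_\lambda)$ changes $c_1$ by $2e$. Hence only finitely many real structures contribute.
\end{proof}

\subsection{Two nonvanishing results}

\begin{lem}\label{lem acyclic}
A real structure on a closed $\lambda$-acyclic 4-manifold is admissible and has odd degree.
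\end{lem}

\begin{proof}
The class $c_1$ is torsion. The number $\sigma(X)=\sigma(\tilde X)-\sigma(X)$ is the signature of $H^2(X;\R_\lambda)$, so it vanishes. Thus $D_A$ and $\D$ have index zero. The group $\pi_0\G$ is $\{\pm1\}$, and $-1$ acts on $\det\D$ at $(A,0)$ by $(-1)^{\ind D_A}=1$. The unique reducible contributes $\pm1$ to \eqref{eq deg}, and every other term is $\pm2$.
\end{proof}

Let $F$ be a closed connected nonorientable surface with a metric. Its orientation cover is a Riemann surface $\Sigma$ with a free antiholomorphic involution $c$. The orientation cover of $F\times F$ is
\[
P(F)=(\Sigma\times\Sigma)/\iota,\qquad \iota=c\times c .
\]
The canonical spinor bundle $\Lambda^{0,*}$ of $\Sigma\times\Sigma$, with $I\psi=\overline{\iota^*\psi}$, gives a real structure on $P(F)$. Its class $\lambda$ is the pullback of $w_1(F)$ from either factor. This structure is compatible with coverings of $F$ by nonorientable surfaces.

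The following is a case of the real version of Taubes' theorem (compare \cite{TW,Bar}). We include the check of orientations.

\begin{pro}\label{pro kahler}
If $\chi(F)$ is even, then $P(F)$ is admissible and has degree $2$.
\end{pro}

\begin{proof}
The K\"ahler form $\omega$ is anti-invariant, so $b^+_\lambda>0$. Let $A_0$ be the canonical connection. Taubes' perturbation is a combination of $F^+_{A_0^t}$ and a large multiple of $i\omega$, so it is allowed in \eqref{eq sw}. For this perturbation the ordinary equations on $\Sigma\times\Sigma$ have exactly one gauge orbit of solutions, and it is nondegenerate \cite{Tau}. It is represented by $z_0=(A_0,\psi_0)$, where $\psi_0\in\Omega^{0,0}$ is a positive constant.

The configuration $u\cdot z_0$ is $I$-invariant exactly when $u\in\G$. So \eqref{eq sw} has a single orbit of solutions, which is irreducible. The real linearization is a direct summand of the ordinary one, so it is invertible. This proves (A1), and gives $\deg=2$ once (A2) is known.

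A harmonic element of $\G$ has the form $u_1(z)u_2(w)$. The reality condition says that $u_1(cz)u_1(z)$ and $u_2(cw)u_2(w)$ are reciprocal constants. After rescaling $u_1$ and $u_2$ by reciprocal unit scalars, both constants are $1$. By symmetry it suffices to treat $u=u_1$.

We compute the action of $u$ along the linear path of reducibles from $A_0$ to $u\cdot A_0$. The summand $d^*+d^+$ does not vary. The Dirac operator is the graded tensor product of a family $\bar\partial_t$ on the first factor with the fixed operator $\bar\partial$ on the second, compatibly with the real structures. It is invertible on the part orthogonal to the harmonic forms of the second factor. Its real determinant line is therefore
\[
(\det\bar\partial_t)^{\otimes(1-g)},
\]
where $g$ is the genus of $\Sigma$. Since $1-g=\chi(F)$ is even, $u$ preserves the orientation.
\end{proof}

\section{The gluing theorem}\label{sec gluing}

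\subsection{Statement and setup}
Let $D=K\times B^r$, where $(K,r)$ is $(S^1,3)$ or $(T^2,2)$. Let $N=K\times S^{r-1}$ be its boundary. A real structure on $D$ is pulled back from $K$, in the sense that it is a product with the spin structure of $B^r$. Its restriction to a collar $N\times\R$ is therefore preserved, up to isomorphism, by simultaneously reflecting $S^{r-1}$ and $\R$.

Suppose we have two disjoint orientation-preserving embeddings of $D$ in $X$. Assume that $\lambda$ is nonzero on both and that they induce isomorphic real structures on $D$. Remove their interiors and identify the boundaries by a reflection of $S^{r-1}$. We call this a \emph{sum} along a pair of circles or tori. The result inherits a real structure, after a choice of isomorphism along $N$. For odd circles the matching condition always holds, since $H^2(S^1;\Z_\lambda)=0$.

In Theorem \ref{thm gluing}, $X^\#$ is obtained by finitely many disjoint sums. We may assume that every component of $X$ takes part.

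Give $N$ the product of a flat metric and a round metric. Let $D^\infty=K\times\R^r$ have a product metric of nonnegative scalar curvature with end $[0,\infty)\times N$. We say that a solution has \emph{finite energy} if $|F_{A^t}|^2+|\nabla_A\psi|^2+|\psi|^4$ is integrable.

\subsection{Boundedness results}

\begin{lem}\label{lem neck}
Suppose that $\lambda$ is nonzero on $K$.
\begin{enumerate}[(1)]
\item The gauge group of $N$ has two components, containing $1$ and $-1$. There is a real connection $B_0$ with $F_{B_0^t}=0$, unique up to the identity component.
\item On $\R\times N$, the operator $\D$ at $(B_0,0)$ is $\partial_t+H$ with $H$ self-adjoint and invertible.
\item On $\R\times N$ and on $D^\infty$, every finite energy solution with $\eta=0$ has $\psi=0$ and $F_{A^t}=0$. On $D^\infty$ this solution is unique up to gauge and nondegenerate.
\end{enumerate}
\end{lem}

\begin{proof}
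Both $N$ and $D$ are $\lambda$-acyclic by the K\"unneth formula. This gives (1), and shows that the part of $H$ acting on forms is invertible. A harmonic real spinor $\psi$ on $N$ is parallel, since the scalar curvature is nonnegative. Then $q(\psi)$ is a parallel twisted form, hence zero. Thus $\psi=0$, proving (2).

In (3), the function $|\psi|^2$ is subharmonic by \eqref{eq weitz}, and square integrable. So it tends to zero at infinity, and vanishes by the maximum principle. Now $F_{A^t}$ is a twisted $L^2$ harmonic form. On a manifold with cylindrical ends such forms inject into cohomology, so $F_{A^t}=0$. Uniqueness and invertibility of $d^*+d^+$ also follow from acyclicity. Finally, an $L^2$ harmonic spinor of either chirality on $D^\infty$ is parallel, hence zero.
\end{proof}

Let $X_1,\dots,X_m$ be the components of $X$. Let $X_i^\infty$ be obtained from $X_i$ by removing the copies of $D$ and attaching cylindrical ends. Let $X^\#(L)$ be $X^\#$ with necks $[-L,L]\times N$. We fix a perturbation $\eta$ supported away from the necks and from the copies of $D$.

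\begin{lem}\label{lem bounded}
Let $z_n$ be solutions on $X^\#(L_n)$ with $L_n\to\infty$. After gauge transformations, a subsequence converges on compact subsets of each $X_i^\infty$ to a finite energy solution. Moreover, for every $\varepsilon>0$ there is an $R$ with the following property. On each unit segment of a neck at distance at least $R$ from both ends, $z_n$ is $\varepsilon$-close to $(B_0,0)$ modulo gauge.
\end{lem}

\begin{proof}
On the necks, \eqref{eq weitz} holds with $C=0$. The maximum principle and integration therefore bound $\sup|\psi|$ and $\int(|\nabla_A\psi|^2+|\psi|^4)$ independently of $L$. The curvature equation bounds $\|F^+_{A^t}\|_{L^2}$, and the Chern--Weil formula then bounds $\|F^-_{A^t}\|_{L^2}$.

The local compactness theorem \cite[Theorem 5.1.1]{KM}, with the Coulomb gauge taken in twisted forms, gives the convergence. If the last assertion failed, translates of the $z_n$ would subconverge to a finite energy solution on $\R\times N$ not equivalent to $(B_0,0)$. This contradicts Lemma \ref{lem neck}.
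\end{proof}

\subsection{Proof of Theorem \ref{thm gluing}}
By the two lemmas, we are gluing at a single nondegenerate critical point with stabilizer $\{\pm1\}$, and no energy is lost in the necks. We use the standard linear theory and exponential decay for this situation; see \cite[Chapters 3--5]{Don} and \cite[Sections 19--20]{KM}. We give the argument in order to keep track of gauge groups and signs.

\subsubsection*{Step 1}
On $X_i^\infty$, consider configurations that differ from $(B_0,0)$ on the ends by an element of $L^2_3$. Let $\G_i$ be the corresponding group of gauge transformations tending to $\pm1$ on each end. Let $\G_i^0$ consist of those tending to $1$ on every end.

Since $H$ is invertible, $\D$ is Fredholm. Under pregluing, indices add and determinant lines multiply. The latter identification commutes with gauge transformations that equal $\pm1$ on the necks.

Apply this first to $X_i$, which is glued from $X_i^\infty$ and copies of $D^\infty$. By Lemma \ref{lem neck}(3), $D^\infty$ has index zero and $-1$ acts trivially on its determinant line. So $X_i^\infty$ has index zero. An element of $\G_i$ can be deformed to be constant on the ends, and then extends over $X_i$. By (A2) for $X_i$, it preserves the orientation.

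Every gauge transformation on $X^\#$ can be deformed to equal $\pm1$ on each neck. Hence (A1) and (A2) hold for $X^\#$. The numbers $b^1_\lambda$ and $b^+_\lambda$ add, because $D$ and $N$ are $\lambda$-acyclic. So (A3) holds as well.

\subsubsection*{Step 2}
The proof of Lemma \ref{lem generic} applies on $X_i^\infty$. Choose $\eta$ so that all solutions on these manifolds are nondegenerate. Every finite energy solution converges on the ends to $(B_0,0)$ modulo gauge, and does so exponentially because $H$ is invertible.

Let $\M_i$ be the set of solutions modulo $\G_i^0$. The argument of Lemma \ref{lem bounded} shows that it is compact. Hence it is a finite set of signed points.

\subsubsection*{Step 3}
Let $\G^0$ be the group of gauge transformations on $X^\#(L)$ whose restriction to every neck lies in the identity component. We claim that, for large $L$, there is a sign-preserving bijection
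\begin{equation}\label{eq bij}
\M_1\times\dots\times\M_m\longrightarrow\{\text{solutions on }X^\#(L)\}/\G^0 .
\end{equation}

Cut off solutions $z_1,\dots,z_m$ in the middle of the necks. The resulting configuration solves the equations up to an error $O(e^{-cL})$. Splicing the inverses of the operators $\D_{z_i}$ shows that its linearization has an inverse bounded independently of $L$. The quadratic terms also satisfy estimates independent of $L$. The contraction principle gives a unique solution in a ball of fixed radius in the gauge slice through this configuration. This solution is nondegenerate, with sign $\prod\epsilon(z_i)$. This defines \eqref{eq bij}.

Conversely, by Lemma \ref{lem bounded} and the invertibility of $H$, any solution decays exponentially from both ends of each neck towards $(B_0,0)$, after a gauge transformation. Since $-1$ fixes $(B_0,0)$, this transformation can be taken in the identity component on each neck. It then extends to an element of $\G^0$. For large $L$ the solution thus lies, modulo $\G^0$, in one of the balls above. This proves surjectivity.

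If two glued solutions were $\G^0$-equivalent for arbitrarily large $L$, the gauge transformations would subconverge to elements of the $\G_i^0$ identifying their pieces. This proves injectivity.

\subsubsection*{Step 4}
On each component of $X^\#$, the subgroup $\G^0$ acts freely and its index in $\G$ is a power of $2$. The orbit of $z$ splits into $[\G:\G^0]/|\Stab(z)|$ orbits of $\G^0$, all of the same sign. Comparing \eqref{eq deg} with \eqref{eq bij}, we see that $\deg(X^\#)$ equals $\prod_i|\#\M_i|$ up to a power of $2$.

The same argument applies to $X$ itself, with each copy of $D^\infty$ contributing a single point. So $\deg(X)$ equals the same product up to a power of $2$. \qed

\section{Surgery along loops of order four}\label{sec surgery}

\subsection{The mapping torus}
From now on, let
\[
Y=\Sigma(2,3,7)=\{z_1^2+z_2^3+z_3^7=0\}\cap S^5 .
\]
Let $\tau$ be complex conjugation. It preserves the orientation of $Y$, has a one-dimensional fixed set, and reverses the Seifert fibers. On the base orbifold $S^2(2,3,7)$ it induces the reflection in a circle through the three cone points.

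Let $M$ be the mapping torus of $\tau$. Its connected double cover is $\tilde M=(\R/2\Z)\times Y$, with $\iota(t,y)=(t+1,\tau y)$. Since $Y$ is a homology sphere, $M$ is $\lambda$-acyclic.

A lift $\tilde\tau$ of $\tau$ to the spin structure has square $-1$, as one sees near the fixed set. So $I_Y=j\tilde\tau$ is an antilinear involution. Together with translation by $1$, it defines a real structure on $M$.

\begin{pro}\label{pro degM}
We have $\deg(M)\in\{3,5\}$.
\end{pro}

This is the analogue of Miyazawa's calculation \cite{Miy}, in which the value is $3$. We will not need to decide between the two values.

\begin{proof}
Give $Y$ a $\tau$-invariant Seifert metric. We use the equations of Mrowka--Ozsv\'ath--Yu \cite{MOY}, whose Dirac operator differs from the Riemannian one by a real constant. On $M$ this is a perturbation $\Theta$.

By \cite[Theorem 1 and Section 5]{MOY}, the irreducible solutions form two copies of the set of effective orbifold divisors of degree less than $-\chi^{\mathrm{orb}}(S^2(2,3,7))/2=1/84$. Only the zero divisor qualifies. So there are two irreducible orbits $[z_+]$, $[z_-]$ and one reducible orbit, and all three are nondegenerate. The spinor of $z_\pm$ lies in the $\pm i$-eigenbundle of Clifford multiplication by the unit vertical vector field.

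The map $I_Y$ is antilinear and reverses this vector field. Hence it preserves both eigenbundles, and so preserves each orbit $[z_\pm]$. Write $I_Yz_\pm=u\cdot z_\pm$. Then $I_Y^2=1$ gives $u\circ\tau=u$. Since $H^1(Y;\Z)=0$, we have $u=e^{if}$ with $f\circ\tau=f$, and $e^{if/2}\cdot z_\pm$ is fixed by $I_Y$. We may thus assume that $z_\pm$ are real. Charge conjugation $j$ exchanges the eigenbundles, so it exchanges the two orbits.

A solution on $S^1\times Y$ gives a gradient trajectory of the Chern--Simons--Dirac functional which is periodic up to gauge. The functional is gauge invariant, so the trajectory is constant. Hence every irreducible solution on $\tilde M$ is gauge equivalent to the pullback of $z_+$ or $z_-$. If the solution is real, so is the gauge transformation.

It follows that the real Coulomb slice of $M$ based at the spin connection contains exactly five solutions. They are the origin and two points from each irreducible orbit. At the irreducible ones, $\D$ is the real part of $\partial_t+H_\pm$ with $H_\pm$ self-adjoint and invertible, so they are nondegenerate. The origin is nondegenerate by acyclicity and the invertibility of the Dirac operator on $Y$.

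Write the Seiberg--Witten map on the slice as $l+Q$, where $l$ is its linearization at the origin. The degree is the absolute value of the Leray--Schauder degree of $\mathrm{id}+l^{-1}Q$, and the origin has local index $1$. Charge conjugation acts linearly on the slice, commutes with this map, and permutes the other four zeros cyclically. These therefore have the same local index. Thus $\deg(M)=|1\pm4|$.
\end{proof}

\begin{lem}\label{lem group}
There is an element $\mu\in G=\pi_1(M)$ which generates $H_1(M;\Z)=\Z$ and satisfies $G/\langle\!\langle\mu^4\rangle\!\rangle\cong\Z/4$.
\end{lem}

\begin{proof}
Take the base point in the fixed set of $\tau$. Then $G=\pi_1(Y)\rtimes\langle t\rangle$, and $t^2$ is central. Let $h$ be the class of a regular fiber. The subgroup $\langle t^2,h\rangle$ is abelian and normal. The quotient is the reflection group
\[
C=\langle r_1,r_2,r_3\mid r_i^2=(r_1r_2)^2=(r_2r_3)^3=(r_1r_3)^7=1\rangle,
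\]
and $t$ maps to a reflection. Choose a lift $\mu$ of $r_1r_3r_2$. Its exponent in $t$ is odd, and after multiplying by a power of $t^2$ we may assume that it is $1$.

Put $a=r_1r_2$ and $b=r_2r_3$. They generate a subgroup of index two in $C$, and
\[
a^2=b^3=1,\qquad aba^{-1}b^{-1}=(r_1r_3r_2)^2 .
\]
The relation $\mu^4=1$ therefore says that the involutions $a$ and $bab^{-1}$ commute. Conjugating by $b$, we see that $a$, $bab^{-1}$ and $b^2ab^{-2}$ commute pairwise. They generate an abelian normal subgroup of $\langle a,b\rangle$ with cyclic quotient.

Hence $G/\langle\!\langle\mu^4\rangle\!\rangle$ is solvable. The perfect group $\pi_1(Y)$ has trivial image in it, and what remains is $\Z/4$.
\end{proof}

Represent $\mu$ by an embedded loop, and let $E$ be its exterior. The identity of $\partial E=S^1\times S^2$ extends to a map
\begin{equation}\label{eq collapse}
E\longrightarrow S^1\times B^3 .
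\end{equation}
The infinite cyclic cover of $M$ is $\R\times Y$, and that of $E$ is acyclic. So \eqref{eq collapse} is a homology equivalence for every local system on the target.

\subsection{The homeomorphism type}

\begin{pro}\label{pro homeo}
Let $V$ be a compact connected 4-manifold whose fundamental group is finite or virtually cyclic. Let $x\subset\operatorname{int}V$ be an orientation-preserving loop of order $4$. Then $V_1=(V\setminus\nu x)\cup E$ is homeomorphic to $V$ relative to the boundary.
\end{pro}

\begin{proof}
The group $\pi_1(V_1)$ is obtained from $\pi_1(V)*G$ by setting $x=\mu$. By Lemma \ref{lem group}, the map $V_1\to V$ given by \eqref{eq collapse} is an isomorphism on fundamental groups.

By Freedman's work \cite{Fr,FQ}, $Y$ bounds a compact contractible topological 4-manifold, and $\tau$ extends to a homeomorphism of it. The mapping torus $U$ of this extension is a topological 5-manifold with $\partial U=M$. The inclusion $\nu\mu\to U$ is a homotopy equivalence, and it is simple because $\mathrm{Wh}(\Z)=0$.

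Attach $U$ to $V\times[0,1]$ by identifying $\nu\mu$ with $\nu x\times\{1\}$. This gives a cobordism from $V$ to $V_1$ relative to the boundary. The inclusion of $V$ is a simple homotopy equivalence. The inclusion of $V_1$ is an isomorphism on $\pi_1$, so by duality it is also a simple homotopy equivalence. The topological $s$-cobordism theorem \cite[Theorem 7.1A]{FQ} holds for finite and virtually cyclic groups, so the cobordism is a product.
\end{proof}

\subsection{Proof of Theorem \ref{thm surgery}}
Applying Proposition \ref{pro homeo} $n$ times shows that $Z_n$ is homeomorphic to $Z$. Let $Z_n'$ be the pullback of $Z'$ under the map $Z_n\to Z$ given by \eqref{eq collapse}. It is obtained from $Z'$ by replacing a neighborhood of each lift of the $n$ loops by a cyclic cover of $E$.

Among these lifts are $n$ parallel copies of $x'$. Let $Z_n''$ be the result of making all the replacements except these $n$. By the homology property of \eqref{eq collapse}, the spin structure and $\varphi$ extend over $Z_n''$, and $Z_n''$ is $\lambda$-acyclic. Example \ref{ex flat} gives it a real structure, whose degree is odd by Lemma \ref{lem acyclic}.

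We orient $Z'$ so that the copies of $E$ along $x'$ have the orientation of $M$. Then $Z_n'$ is the sum of $Z_n''$ and $n$ copies of $M$ along odd circles. It is again $\lambda$-acyclic, so its degree is odd. Theorem \ref{thm gluing} and Proposition \ref{pro degM} give
\[
\deg(Z_n')=\deg(Z_n'')\deg(M)^n\ge3^n .
\]
If $Z'\to Z$ has $k$ sheets, then $\delta_k(Z_n)\ge3^n$. The last assertion follows from Lemma \ref{lem finite}. \qed

\section{Exotic homology spheres}\label{sec sphere}

\subsection{Construction}
Let $F=\#^3\R P^2$. It contains three disjoint one-sided curves $\alpha_1,\alpha_2,\alpha_3$ whose complement is a pair of pants, and
\[
\pi_1(F)=\langle\alpha_1,\alpha_2,\alpha_3\mid\alpha_1^2\alpha_2^2\alpha_3^2\rangle .
\]
Write $\beta_1,\beta_2,\beta_3$ for the same curves in a second copy of $F$. Put $P=P(F)$, so that $\chi(P)=2$.

The preimage of $\alpha_i\times\beta_j$ in $P$ is a torus $T_{ij}$, with
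\[
\pi_1(T_{ij})=\Lambda:=\{\alpha_i^p\beta_j^q\mid p+q\text{ even}\}.
\]
Its normal bundle is flat and orientable, hence trivial. The loop $\alpha_i\beta_j$ is odd. The nine tori are disjoint, and we let $W$ be their exterior.

We first show that $W$ can be filled to give a homology sphere. Ratcliffe and Tschantz \cite{RT} obtained aspherical homology spheres from a different torus complement in this way.

\begin{lem}\label{lem fill}
There are classes $\gamma_{ij}\in H_1(\partial\nu T_{ij})$ which together generate $H_1(W)$, and such that $\gamma_{ij}$ and the meridian of $T_{ij}$ are part of a basis of $H_1(\partial\nu T_{ij})$.
\end{lem}

\begin{proof}
Let $\Pi\subset F$ be the open pair of pants. The complement of the nine tori in $F\times F$ is $(\Pi\times F)\cup(F\times\Pi)$. By van Kampen's theorem its fundamental group is
\[
\big\langle\alpha_i,\beta_j\ \big|\ [\alpha_i^2,\beta_j],\ [\alpha_i,\beta_j^2],\ \alpha_1^2\alpha_2^2\alpha_3^2,\ \beta_1^2\beta_2^2\beta_3^2\big\rangle .
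\]
All six generators reverse orientation. The corresponding double cover of the presentation complex has two vertices and twelve edges $a_i,a_i',b_j,b_j'$. Orient all edges from the first vertex to the second.The 1-cycles are the combinations of edges with coefficient sum zero. The lifts of the commutator relations have zero boundary. Thus $H_1(W)$ is the group of 1-cycles modulo
\begin{equation}\label{eq rel}
\sum_i(a_i-a_i')=0,\qquad\sum_j(b_j-b_j')=0 .
\end{equation}

The same computation for a product of two M\"obius bands identifies $H_1(\partial\nu T_{ij})$ with the 1-cycles in $a_i,a_i',b_j,b_j'$. The meridian is $a_i+a_i'-b_j-b_j'$. Put
\begin{gather*}
\gamma_{11}=a_1-a_1',\quad\gamma_{22}=a_2-a_2',\quad\gamma_{21}=b_1-b_1',\quad\gamma_{12}=b_2-b_2',\\
\gamma_{ij}=a_i-b_j\quad\text{if }i=3\text{ or }j=3 .
\end{gather*}
Each of these, together with the meridian, is part of a basis.

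Now set all $\gamma_{ij}$ equal to zero. The first four and \eqref{eq rel} give $a_i=a_i'$ and $b_j=b_j'$ for all $i,j$. The other five then identify all the edges. So every 1-cycle becomes zero.
\end{proof}

Let $J\subset Y=\Sigma(2,3,7)$ be a regular fiber. We identify $S^1\times\nu J$ with $T^2\times B^2$ using the Seifert fibration. Let $X_0$ be the fiber sum of $P$ with nine copies of $S^1\times Y$, along $T_{ij}$ and $S^1\times J$. We choose the gluing maps to send meridian to meridian, and to send the null-homologous longitude of $J$ to $\gamma_{ij}$. This is possible by Lemma \ref{lem fill}. Composing with a reflection, each gluing map determines an identification $\nu T_{ij}=T^2\times B^2$ as in Section \ref{sec gluing}.

The manifold $S^1\times(Y\setminus\nu J)$ has the homology of $T^2\times B^2$, and the longitude generates the kernel of the map on $H_1$ from its boundary. Hence
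\[
H_1(X_0)=H_1(W)/\langle\gamma_{ij}\rangle=0,\qquad\chi(X_0)=\chi(P)=2 .
\]
Thus $X_0$ is an integral homology 4-sphere. Fix an embedded loop $\gamma$ in a collar of $\partial\nu T_{11}$ in $W$, homotopic in $P$ to $\alpha_1\beta_1$.

\subsection{A finite cover of nonzero degree}

\begin{pro}\label{pro cover}
There is a connected finite cover $X_0'\to X_0$ with an admissible real structure of nonzero degree, such that every component of the preimage of $\gamma$ is odd and covers $\gamma$ three times.
\end{pro}

\begin{proof}
We cover each summand separately, in such a way that the covers agree near the tori. Let $\tilde T\to T^2$ be the 9-fold cover given by multiplication by $3$.

\subsubsection*{Step 1}
Choose two distinct conjugate 3-cycles $h_1,h_2$ in the alternating group $A_4$. They generate $A_4$, and $h_3=(h_1h_2)^{-1}$ is also a 3-cycle. Sending $\alpha_i$ to $h_i^{-1}$ defines a surjection $\pi_1(F)\to A_4$. Let $F'$ be the corresponding regular cover. It is nonorientable, since $\alpha_i^3$ lifts, and $\chi(F')=-12$.

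By Proposition \ref{pro kahler}, the cover $P'=P(F')$ of $P$ is admissible and has degree $2$. Its real structure is pulled back from $P$. Over $T_{ij}$ this regular cover corresponds to the subgroup
\[
\Lambda\cap\langle\alpha_i^3,\beta_j^3\rangle=3\Lambda .
\]
So every component of the preimage of $\nu T_{ij}$ is the cover $\tilde T\times B^2\to T^2\times B^2$. For fixed $i,j$, all these components carry the same real structure, which we call $\mathfrak r_{ij}$. Its class $\lambda$ is nonzero, because the cover has odd degree. The lifts of $\gamma$ to $P'$ have degree three and are odd.

\subsubsection*{Step 2}
Fix $i,j$. The hyperbolic orbifold $S^2(2,3,7)$ is finitely covered by a closed surface $S$ of positive genus. Pulling back $Y$ gives a circle bundle over $S$ which covers $Y$, and to which regular fibers lift homeomorphically.

Passing to further covers of $S$, we can make the Euler number divisible by any prescribed integer. Write it as $3e$. The bundle then has a fiberwise triple cover $Y'$, with Euler number $e$. Let
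\[
B_{ij}=S^1\times Y'\longrightarrow S^1\times Y
\]
be a triple cover on the first factor as well. It is a $\tilde T$-bundle over $S$. Each component of the preimage of $S^1\times\nu J$ is a neighborhood of a fiber, and is the cover $\tilde T\times B^2\to T^2\times B^2$.

We claim that, if $e$ is sufficiently divisible, $B_{ij}$ has a real structure restricting to $\mathfrak r_{ij}$ on each of these neighborhoods. The product $\tilde T\times S$ has such a structure, obtained from $\mathfrak r_{ij}$ and any spin structure on $S$. We obtain $B_{ij}$ from it by regluing one other fiber neighborhood, using the $e$-th power of a fixed shear of $T^3$. There are only finitely many real structures on $T^3$, since $H^2(T^3;\Z_\lambda)$ is finite for $\lambda\ne0$. A sufficiently divisible power of the shear therefore preserves all of them. This proves the claim.

Since $\lambda$ is nonzero on its fibers, $B_{ij}$ is $\lambda$-acyclic. By Lemma \ref{lem acyclic} it is admissible and has odd degree.

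\subsubsection*{Step 3}
Take enough copies of $P'$ and of each $B_{ij}$ that, for every $i,j$, the lifts of $T_{ij}$ and the lifts of the corresponding $S^1\times J$ are equal in number. Pair them, and form the sums using the lifted gluing maps. The result is a finite cover of $X_0$. By Theorem \ref{thm gluing} it is admissible and has nonzero degree. Let $X_0'$ be any component.
\end{proof}

\subsection{Proof of Theorem \ref{thm sphere}}
Let $Z=S^1\times\Sigma(2,3,5)$. Let $x$ be a loop of order $4$ in a slice $\{\mathrm{pt}\}\times\Sigma(2,3,5)$, and let $s=S^1\times\{\mathrm{pt}\}$ be disjoint from it. Let $V\supset x$ be the product of an interval with the punctured $\Sigma(2,3,5)$, disjoint from a neighborhood of $s$.

Let $Z'\to Z$ be the 90-fold cover corresponding to the subgroup $3\Z\times\langle x\rangle$. Let $\varphi$ send both generators of this subgroup to $1\in\Z/4$. The circle factor of $Z'$ is odd, so the hypotheses of Theorem \ref{thm surgery} hold. We obtain manifolds $Z_n$ and covers $Z_n'$ whose degrees are odd and at least $3^n$. The loop $s\subset Z_n$ has $30$ lifts to $Z_n'$. Each is odd and covers $s$ three times.

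For $n\ge0$ define
\[
X(n)=(X_0\setminus\nu\gamma)\cup_{S^1\times S^2}(Z_n\setminus\nu s),
\]
using the same gluing map for all $n$. Since $Z\setminus\nu s$ has the homology of $S^1\times B^3$, the manifold $X=X(0)$ is an integral homology 4-sphere. The surgeries take place inside $V$, so every $X(n)$ is homeomorphic to $X$ by Proposition \ref{pro homeo}.

Let $l$ be the number of lifts of $\gamma$ to $X_0'$. Take $30$ copies of $X_0'$ and $l$ copies of $Z_n'$. Pair the $30l$ lifts of $\gamma$ with the $30l$ lifts of $s$, and form the sums using the lifted gluing map. This gives a cover of $X(n)$ with $90l$ sheets.

Any component of this cover is a sum along odd circles of copies of $X_0'$ and at least one copy of $Z_n'$. By Theorem \ref{thm gluing} and Proposition \ref{pro cover}, it is admissible, and its degree is a nonzero integer whose odd part is at least $3^n$. Therefore
\[
\delta_{90l}(X(n))\ge3^n .
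\]
The number $l$ does not depend on $n$. By Lemma \ref{lem finite}, the manifolds $X(n)$ represent infinitely many diffeomorphism types. \qed

\end{document}
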